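# Uniqueness of Branches in Iteration Trees

Claude

*Autonomous unpublished manuscript*

## 1. Definition of the Trees

### Notation

We work in ZFC. Countability and cofinality are computed in $V$ unless another model is named.

An iteration tree $\mathcal T$ on $V$ has models $M_\alpha$ with $M_0=V$, extenders $E_\alpha\in M_\alpha$, a tree order $\prec$, and embeddings $i_{\beta,\alpha}$. Put
$$\kappa_\alpha=\operatorname{crit}(E_\alpha),\qquad \lambda_\alpha=\operatorname{len}(E_\alpha),\qquad \delta_\alpha=\sup_{\beta<\alpha}\lambda_\beta,$$
and let $\alpha^*$ be the $\prec$-predecessor of $\alpha+1$. In this paper a *tree* is always normal and uses strongly closed short extenders. That is:

1. In $M_\alpha$, the ordinal $\lambda_\alpha$ is inaccessible, $\kappa_\alpha<\lambda_\alpha\le i_{E_\alpha}(\kappa_\alpha)$, and $V_{\lambda_\alpha}\subseteq\operatorname{Ult}(V,E_\alpha)$.
2. The lengths $\lambda_\alpha$ are nondecreasing, $\alpha^*$ is the least $\beta$ with $\kappa_\alpha<\lambda_\beta$, and $M_{\alpha+1}=\operatorname{Ult}(M_{\alpha^*},E_\alpha)$.
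3. At limit nodes we take the direct limit along a cofinal branch. Every $M_\alpha$ is well founded.

For a branch $b$, the direct limit is $M_b$ and the limit maps are $i_{\alpha,b}$.

**Definition 1.1.** A tree is *nice* if no $\lambda_\alpha$ is measurable in $M_\alpha$. It is *spaced* if $\delta_\alpha<\lambda_\alpha$ for every limit $\alpha$ such that $E_\alpha$ is defined.

Our main result is the unique branch hypothesis (UBH) for these trees. It needs no assumption beyond ZFC.

**Theorem 1.2.** *A nice tree on $V$ of limit length has at most one cofinal well founded branch. The same holds for every countable spaced tree, and in particular for every tree of length $\omega$.*

Martin and Steel [MS] formulated UBH and showed that it gives the existence of branches for countable trees. Some restriction on the extenders is necessary: Woodin, and then Neeman and Steel [NS], found counterexamples using an extender which violates clause (1). The nonmeasurability condition is taken from Steel [St2].

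Earlier positive results had smallness hypotheses. Steel [St1] and Sargsyan and Trang [ST1, ST2] obtained inner models with large cardinals from failures of UBH. Neeman [Ne] proved enough iterability to build mice somewhat past a Woodin limit of Woodin cardinals. Iterability beyond that level has remained open; see the introduction to [BLS]. Mitchell's normalization argument [Mi] assumes unique branches for normal trees, and Schlutzenberg's [Sc] assumes a normal strategy with condensation.

Here is the idea. Suppose that $b$ and $c$ are distinct cofinal well founded branches, and let $\delta=\sup\lambda_\alpha$. We show that the comparison between a well ordering of $\delta$ in $M_b$ and one in $M_c$ is coded by a countable sequence from their common $V_\delta$. So "is shorter than" can be expressed in the logic $L_{\omega_1\omega_1}$. Formulas of this logic distinguish only a small number of types in a fixed model on $b$. It follows that the ordinals coming from a fixed model on $c$ cannot be cofinal in $(\delta^+)^{M_b}$. This is impossible if $(\delta^+)^{M_b}\le(\delta^+)^{M_c}$.

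### Basic facts

The following are standard [MS].

**(a)** If $\beta<\alpha$ then $M_\beta$ and $M_\alpha$ have the same $V_{\lambda_\beta}$. We write $N_\nu$ for $V_\nu^{M_\alpha}$, where $\alpha$ is any node with $\nu\le\lambda_\alpha$ or $\nu\le\delta_\alpha$.

**(b)** If $\beta\prec\alpha$ then $\delta_\beta\le\operatorname{crit}(i_{\beta,\alpha})<\lambda_\beta$. Every member of $M_\alpha$ has the form $i_{\beta,\alpha}(f)(a)$ with $f\in M_\beta$ and $a\in N_{\delta_\alpha}$.

**(c)** The models $M_\alpha$ and $M_{\alpha^*}$ have the same $V_{\kappa_\alpha+2}$. Every member of $M_{\alpha+1}$ is $i_{\alpha^*,\alpha+1}(f)(a)$ for some $f\in M_{\alpha^*}$ with domain $N_{\kappa_\alpha}$ and some $a\in N_{\lambda_\alpha}$. The relation $a\in i_{\alpha^*,\alpha+1}(A)$, for $a\in N_{\lambda_\alpha}$ and $A\in N_{\kappa_\alpha+1}$, belongs to $M_\alpha$.

By (b), the lengths are not eventually constant in a tree of limit length which has a cofinal branch.

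For a limit ordinal $\nu$, call a model $M$ *$\nu$-covering* if every countable subset of $M$ is contained in the range of a function in $M$ with domain $V_\nu^M$. This property persists when $\nu$ is increased. It implies that each regular cardinal of $M$ above $|V_\nu|^M$ has uncountable cofinality.

**Proposition 1.3.**

1. *Each $M_\alpha$ is $\max(\omega,\delta_\alpha)$-covering.*
2. *If $\mathcal T$ is spaced and $E_\alpha$ is defined, then there is $\nu<\lambda_\alpha$ such that both $M_\alpha$ and $M_{\alpha+1}$ are $\nu$-covering. In particular $\operatorname{cf}(\lambda_\alpha)>\omega$.*
3. *Every countable nice tree is spaced.*

*Proof.* (1) Let $x_k=i_{0,\alpha}(f_k)(a_k)$ with $a_k\in N_{\delta_\alpha}$, and put $\vec f=\langle f_k:k<\omega\rangle$. The function $(k,a)\mapsto i_{0,\alpha}(\vec f)(k)(a)$ covers the $x_k$.

(2) We use induction on $\alpha$. The model $M_\alpha$ is $\nu$-covering for some $\nu<\lambda_\alpha$. This follows from (1) if $\alpha$ is zero or a limit, and from the induction hypothesis otherwise.

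Now let $x_k=i_{0,\alpha+1}(f_k)(a_k)$ with $a_k\in N_{\lambda_\alpha}$. Cover the $a_k$ by a function $h:N_\nu\to N_{\lambda_\alpha}$ in $M_\alpha$. By inaccessibility $h\in N_{\lambda_\alpha}\subseteq M_{\alpha+1}$. Then $(k,z)\mapsto i_{0,\alpha+1}(\vec f)(k)(h(z))$ covers the $x_k$.

(3) Suppose that $\alpha$ is a limit and $\lambda_\alpha=\delta_\alpha$. Choose $\beta\prec\alpha$ and $\lambda$ with $i_{\beta,\alpha}(\lambda)=\lambda_\alpha$. In $M_\beta$, the cardinal $\lambda$ is inaccessible and not measurable. By (c), each critical point along the branch is measurable in the model to which its extender is applied. So $i_{\beta,\alpha}$ is continuous at $\lambda$, and $\operatorname{cf}(\lambda)=\operatorname{cf}(\delta_\alpha)=\omega$.

On the other hand, $i_{\beta,\alpha}(\lambda)>\operatorname{crit}(i_{\beta,\alpha})$ and $\lambda$ is not measurable, so $\lambda>\operatorname{crit}(i_{\beta,\alpha})\ge\delta_\beta$. Then (1) gives $\operatorname{cf}(\lambda)>\omega$, a contradiction. ∎

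The next proposition is a case of Mitchell's passage from a support to an embedded tree [Mi, §§1–2]. Here and below, $V_\Theta$ is a sufficiently elementary rank initial segment of $V$ containing the objects in question.

**Proposition 1.4.** *Let $\mathcal T$ be nice, let $X$ be an elementary substructure of $V_\Theta$ with $\mathcal T\in X$, and let $\alpha\mapsto\alpha'$ enumerate $X\cap\operatorname{lh}(\mathcal T)$. There are a nice tree $\mathcal T_X$ on $V$, with the induced tree order, and elementary maps $\psi_\alpha:M^X_\alpha\to M_{\alpha'}$ such that:*

1. *$\psi_0=\mathrm{id}$, the maps commute with the tree embeddings, and $\psi_\alpha(E^X_\alpha)=E_{\alpha'}$;*
2. *if $\beta<\alpha$ then $\psi_\beta$ and $\psi_\alpha$ agree on the sets of rank less than $\lambda^X_\beta$;*
3. *$X\cap M_{\alpha'}\subseteq\operatorname{ran}\psi_\alpha$.*

*Proof.* Given $\psi_\alpha$, let $E=\psi_\alpha^{-1}(E_{\alpha'})$. For $\beta\le\alpha$ we have
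$$\operatorname{crit}(E)<\lambda^X_\beta\iff\kappa_{\alpha'}<\lambda_{\beta'}.$$
The forward implication follows from (2). For the converse, (3) gives $\bar\kappa<\lambda^X_\beta$ with $\psi_\beta(\bar\kappa)=\kappa_{\alpha'}$, and then $\psi_\alpha(\bar\kappa)=\kappa_{\alpha'}$ by (2). Clause (2) also shows that the lengths do not decrease.

Thus $E$ is applied to the model $M^X_\beta$ with $\beta'=(\alpha')^*$. The shift lemma gives the next map,
$$\psi_{\alpha+1}\bigl(i_E(f)(a)\bigr)=i_{\beta',\alpha'+1}(\psi_\beta(f))(\psi_\alpha(a)).$$
It satisfies (3) because each member of $X\cap M_{\alpha'+1}$ has a representation in $X$.

If $\alpha$ is a limit then so is $\alpha'$, and the predecessors of $\alpha'$ in $X$ are cofinal in $X\cap\alpha'$. Take the direct limit along the corresponding branch. Clause (3) again follows from the elementarity of $X$. ∎

If a nice tree has distinct cofinal well founded branches $b$ and $c$, apply this to $\mathcal T^\frown b$ and $\mathcal T^\frown c$ with the same countable $X$. The result is a countable nice tree with two cofinal well founded branches. By Proposition 1.3(3), it therefore suffices to prove Theorem 1.2 for countable spaced trees. We do so in Sections 3 and 4, which do not depend on Section 2.

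## 2. Two Applications

The first application is the iterability of $V$. The passage from uniqueness to existence is essentially known: the countable case is due to Martin and Steel, and the use of a supercompact cardinal goes back to Woodin (see [St2]). We include the deductions for our class of trees.

**Theorem 2.1.** *Let $\mathcal T$ be a nice tree on $V$.*

1. *If $\mathcal T$ has a last model, then every choice of a next extender allowed in a nice tree gives a well founded ultrapower.*
2. *If $\mathcal T$ has limit length, and this length is less than all of its critical points, then $\mathcal T$ has exactly one cofinal well founded branch.*
3. *The same conclusion holds for every limit length if there is a supercompact cardinal below all the critical points.*

We use the realization theorem of Martin and Steel [MS, Theorem 3.12]. A branch is *maximal* if it has limit order type and is not the set of predecessors of a node. A tree is *plus two* if $\sup\{\kappa_\alpha:\alpha^*\le\beta\le\alpha\}+2\le\lambda_\beta$ for each $\beta$.

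> Let $\pi:H\to V_\Theta$ be elementary, with $H$ countable and transitive. Let $\mathcal U$ be a countable plus two tree on $H$, whose last model, if any, is not assumed to be well founded. Then for some $e$, which is either a maximal branch or the last node, there is an elementary $\sigma:M^{\mathcal U}_e\to V_\Theta$ with $\sigma\circ i^{\mathcal U}_{0,e}=\pi$.

Countable nice trees are plus two, by Proposition 1.3.

*Proof of Theorem 2.1.* Suppose first that $\mathcal T$ is a countable counterexample to (1) or (2). In case (1), add the ill founded ultrapower as a last model. By Theorem 1.2, every maximal branch $e$ is ill founded. Choose nodes $\alpha^e_0\prec\alpha^e_1\prec\cdots$ in $e$ and ordinals $\gamma^e_k$ with
$$i_{\alpha^e_k,\alpha^e_{k+1}}(\gamma^e_k)>\gamma^e_{k+1}.$$

Sets of branches have countable rank, so they belong to every model and are fixed by every embedding. We claim that any function from a set of branches into a well founded model $M_\alpha$ of the tree is a countable union of functions in $M_\alpha$. This follows by induction on $\alpha$. At a limit, split the domain according to the first model on the branch from which the value comes. At $\alpha+1$, write the values as $i_{\alpha^*,\alpha+1}(f_e)(a_e)$ and apply the induction hypothesis to $e\mapsto f_e$ and $e\mapsto a_e$. The pieces of the latter function lie in $N_{\lambda_\alpha}\subseteq M_{\alpha+1}$.

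So for each $k$ we can split $e\mapsto\gamma^e_k$ into countably many functions $\Gamma$ such that $\alpha^e_k$ has a constant value $\alpha$ on $\operatorname{dom}\Gamma$, and $\Gamma\in M_\alpha$. Take $\pi:H\to V_\Theta$ with all these objects in its range, and use bars for preimages. Apply the realization theorem to $\bar{\mathcal T}$. Its last model, if any, is ill founded, so we obtain a maximal branch $e$ and a map $\sigma$.

Let $\Gamma_k$ be the piece at level $k$ whose domain contains $e$, and put
$$\Delta_k=\sigma\bigl(\bar i_{\alpha^e_k,e}(\bar\Gamma_k)\bigr).$$
Since $\sigma\circ\bar i_{0,e}=\pi$, we have $\operatorname{dom}\Delta_k=\operatorname{dom}\Gamma_k$. By elementarity, $\Delta_k>\Delta_{k+1}$ on their common domain. Thus the ordinals $\Delta_k(e)$ form a descending sequence, a contradiction.

Clause (1) for arbitrary $\mathcal T$ follows from the construction in Proposition 1.4. Take a countable $X$ containing the new extender and representations of a descending sequence in its ultrapower. The corresponding extension of $\mathcal T_X$ would be ill founded.

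For (2), let $G$ be generic for $\operatorname{Col}(\omega,\operatorname{lh}\mathcal T)$. This forcing is smaller than the critical points, so $\mathcal T$ lifts to a countable nice tree on $V[G]$ with models $M_\alpha[G]$. The two trees have the same well founded branches. By the countable case in $V[G]$, there is exactly one cofinal well founded branch. By homogeneity it belongs to $V$.

For (3), let $\mu$ be the supercompact cardinal. Take $j:V\to P$ with critical point $\mu$, such that $j(\mu)>\Theta$ and $P$ is closed under sequences of length $|V_\Theta|$. In $P$, form $\mathcal U=j(\mathcal T)_X$ for $X=j[V_\Theta]$. This tree has the same length and tree order as $\mathcal T$.

The embeddings of $j(\mathcal T)$ are the identity on $j(\mu)$, and hence so are the maps $\psi_\alpha$. Therefore the critical points of $\mathcal U$ are at least $j(\mu)$. By (2) in $P$, the tree $\mathcal U$ has a cofinal well founded branch $b$.

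If $M_b^{\mathcal T}$ were ill founded, ordinals below $\Theta$ would witness this. The maps $\psi_\alpha^{-1}\circ j$ are defined on $\Theta$, preserve order, and commute with the tree embeddings. They would carry the witness to a descending sequence in $M^{\mathcal U}_b$. ∎

The second application is the iterability conjecture for countable elementary submodels, for nice trees.

**Corollary 2.2.** *Let $H$ be countable and transitive, and let $\pi:H\to V_\Theta$ be elementary. Then $H$ is $(\omega_1+1)$-iterable for nice trees.*

*Proof.* Copy a tree on $H$ to $V$ using $\pi$. For $\beta<\alpha$, the copy maps at $\beta$ and $\alpha$ agree on $\lambda_\beta+1$, so the copy is again a nice tree. At each limit choose its unique cofinal well founded branch. By Theorem 2.1 this is always possible and all models of the copy are well founded. The models of the original tree embed into them. ∎

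Iterability of the background universe is the hypothesis on which the fully backgrounded constructions of [MiS] and [St2] depend. In [St2] the background extenders are chosen so that the lifted trees are nice, and unique iterability for such trees is assumed. Theorem 2.1 proves it for trees of length at most $\omega_1$, and for trees of every length above a supercompact cardinal. Combined with those constructions, which we do not repeat, this gives iterable mice with superstrong cardinals from large cardinal hypotheses alone.

## 3. Definability over the Models

In this section $\mathcal T$ is countable and spaced.

**Definition 3.1.** Let $M$ be a transitive model.

1. A *variable over $M$* is a symbol $v$ with a nonempty range $X_v\in M$. An *atom over $M$* is a statement $(v_1,\dots,v_k)\in S$ with $S\in M$.
2. *Formulas over $M$* are built from atoms by negation, countable conjunction, and existential quantification over a countable set of variables. They are interpreted in $V$, so an assignment need not belong to $M$.
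3. A subset of a member of $M$ is *definable over $M$* if it is defined by such a formula with finitely many free variables.
4. A set $Z\subseteq X\in M$ is *countably determined over $M$* if there are $z_k\in M$, for $k<\omega$, such that for $x\in X$ the truth of $x\in Z$ depends only on $\{k:x\in z_k\}$.

Each formula has countably many variables and parameters, and a countable quantifier rank. The term "countably determined" is borrowed from Henson's work in nonstandard analysis.

**Theorem 3.2.** *For every node $\eta$, each set which is definable over $M_\eta$ is countably determined over $M_\eta$.*

The proof uses the fact that an earlier model influences the later part of a tree only through sets of small rank. This also underlies the use of plus two trees in [MS]. We express it with back and forth types in the manner of Karp, and of Feferman and Vaught.

### Types

We first allow formulas to involve all the models up to $M_\eta$. Give each variable $v$ a *node* $\xi\le\eta$ and a nonempty range $X_v\in M_\xi$. For $\xi<\eta$, a *message from $\xi$* is an expression $h(v_1,\dots,v_k)$ in which the variables have node $\xi$, the function $h$ is in $M_\xi$, and $\operatorname{ran}h\in N_{\lambda_\xi}$.

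An *$\eta$-atom* is a statement $(t_1,\dots,t_k)\in S$, where $S\in M_\eta$ and each $t_j$ is either a variable of node $\eta$ or a message. The *$\eta$-formulas* are built from $\eta$-atoms as in Definition 3.1.

Fix an $\eta$-formula $\varphi$ and a node $\xi\le\eta$. Call $\nu$ *adequate at $\xi$* if $M_\xi$ is $\nu$-covering and $V_\nu^{M_\xi}$ contains all values of the messages of $\varphi$ from $\xi$. When $\xi=\eta$, we require this of all the messages of $\varphi$.

Given such a $\nu$, choose $\Gamma\in M_\xi$ with domain $V_\nu^{M_\xi}$ whose range contains the parameters of $\varphi$ at $\xi$. These are the ranges of the variables of node $\xi$, together with the functions $h$ in messages from $\xi$ if $\xi<\eta$, or the sets $S$ if $\xi=\eta$.

Work in $M_\xi$. Let $Y$ be a rank initial segment of limit height containing $\Gamma$, and let $G$ be the set of functions from $V_\nu$ to $Y$. For $g,g'\in G$, let $g\oplus g'$ send $(0,z)$ to $g(z)$, send $(1,z)$ to $g'(z)$, and send everything else to $\emptyset$. For $r<\omega_1$ define
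$$\operatorname{tp}_r(g)=\Bigl(\operatorname{Th}\bigl(Y,\in,z,\Gamma(z),g(z)\bigr)_{z\in V_\nu},\ \bigl\langle\{\operatorname{tp}_q(g\oplus g'):g'\in G\}:q<r\bigr\rangle\Bigr).$$
Here $\operatorname{Th}$ is the first order theory, with constant symbols indexed by $z$. All these types belong to $V_{\nu+\omega_1}$, and $\operatorname{tp}_r(g)$ determines $\operatorname{tp}_q(g)$ for $q<r$.

Back in $V$, call two countable families $\langle s_j\rangle$ and $\langle s'_j\rangle$ from $Y$ *$r$-equivalent* if there are $g,g'\in G$ and $z_j\in V_\nu^{M_\xi}$ such that
$$\operatorname{tp}_r(g)=\operatorname{tp}_r(g'),\qquad s_j=g(z_j),\qquad s'_j=g'(z_j).$$

**Lemma 3.3.** *Suppose that adequate ordinals have been chosen at the nodes in a set $I\subseteq\eta+1$. Let $\psi$ be a subformula of $\varphi$ of rank at most $r$. Let $s$ and $s'$ be assignments whose parts at $\xi$ are $r$-equivalent for $\xi\in I$ and equal for $\xi\notin I$. Then $\psi[s]$ holds if and only if $\psi[s']$ does.*

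*Proof.* We use induction on $\psi$. For $\xi\in I\cap\eta$, the theories record the values of the messages from $\xi$. So every message has the same value under $s$ and $s'$. If $\eta\in I$, these values are named by constants at $\eta$, and the theory there records the truth of each atom. This proves the atomic case. The connectives are immediate.

For a quantifier, let $q<r$ be the rank of its matrix, and let $\tilde s$ be a witness for $s$. At each $\xi\in I$, let $g,g'$ witness the $r$-equivalence. By covering, the part of $\tilde s$ at $\xi$ has the form $\langle\tilde g(\tilde z_l)\rangle_l$ with $\tilde g\in G$. Choose $\tilde g'\in G$ with
$$\operatorname{tp}_q(g'\oplus\tilde g')=\operatorname{tp}_q(g\oplus\tilde g).$$
The values $\tilde g'(\tilde z_l)$ lie in the required ranges, since the theory records this. Use them at $\xi$, and keep $\tilde s$ at the nodes outside $I$. By the induction hypothesis the result is a witness for $s'$. The converse is symmetric. ∎

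**Lemma 3.4.** *An $\eta$-formula whose free variables all have node $\eta$ is equivalent to a formula over $M_\eta$.*

*Proof.* Let $\varphi$ be the formula, and let $\xi<\eta$. There are only countably many messages, so Proposition 1.3(2) gives an adequate $\nu<\lambda_\xi$ at $\xi$. In $M_\xi$, choose a nonempty $H_\xi\subseteq Y$ of size less than $\lambda_\xi$ with the following property:

> For all $g:V_\nu\to H_\xi$, $\tilde g\in G$ and $q<\omega_1$, there is $\tilde g':V_\nu\to H_\xi$ with $\operatorname{tp}_q(g\oplus\tilde g')=\operatorname{tp}_q(g\oplus\tilde g)$.

Since $\lambda_\xi$ is inaccessible there, such a set is obtained by closing off in $|V_\nu|^+$ steps.

For all $\xi<\eta$ at once, restrict the variables of node $\xi$ to $H_\xi$. We claim that this does not change the truth of any subformula under an assignment from the restricted ranges. Only the quantifier step needs checking. At each $\xi$, cover the assignment by some $g:V_\nu\to H_\xi$ in $M_\xi$, and cover a witness by some $\tilde g$. Replacing $\tilde g$ by $\tilde g'$ gives a witness in the restricted ranges, by Lemma 3.3.

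Now use a bijection in $M_\xi$ to identify $H_\xi$ with an ordinal below $\lambda_\xi$. Each restricted range and each restricted message function becomes a member of $N_{\lambda_\xi}\subseteq M_\eta$. Each $\eta$-atom therefore becomes an atom over $M_\eta$. ∎

### Terms

We next describe the models after $M_\eta$ in terms of those up to $M_\eta$.

**Definition 3.5.** The *$\eta$-terms*, each with a node, are generated by the following rules.

1. A variable of node $\xi\le\eta$ is a term of node $\xi$.
2. If $t_1,\dots,t_k$ have node $\gamma$, where $k\ge0$, and $F\in M_\gamma$ is a function defined at their values, then $F(t_1,\dots,t_k)$ has node $\gamma$.
3. If $t$ has node $\beta\prec\gamma$, and every $\gamma'$ with $\beta\prec\gamma'\preceq\gamma$ is greater than $\eta$, then $i_{\beta,\gamma}(t)$ has node $\gamma$.
4. Let $\alpha\ge\eta$. Suppose that $t$ has node $\alpha^*$ and its values are functions on $N_{\kappa_\alpha}$, and that $t'$ has node $\alpha$ and values in $N_{\lambda_\alpha}$. Then $i_{\alpha^*,\alpha+1}(t)(t')$ has node $\alpha+1$.

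The values of a term of node $\gamma$ all lie in some one member of $M_\gamma$. The term is *small* if they lie in a member of $N_{\lambda_\gamma}$. A *$\gamma$-statement* has the form $(t_1,\dots,t_k)\in S$, where $S\in M_\gamma$ and each $t_j$ either has node $\gamma$ or is small and has node less than $\gamma$.

**Lemma 3.6.**

1. *Every nonempty $X\in M_\gamma$ is the union of the sets of values of countably many $\eta$-terms of node $\gamma$.*
2. *If $\gamma\ge\eta$, then every $\gamma$-statement is equivalent to an $\eta$-atom.*

*Proof.* We prove both clauses by induction on $\gamma$. If $\gamma\le\eta$, a single variable suffices for (1). Terms of node at most $\eta$ use only the first two rules, so the small terms of node less than $\eta$ are messages. This gives (2) for $\gamma=\eta$.

Now let $\gamma>\eta$. In proving (2), we absorb the outer applications of rule 2 into $S$. Thus we may assume that each term of node $\gamma$ in the statement ends with rule 3 or rule 4.

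Suppose that $\gamma=\alpha+1$, and write $i=i_{\alpha^*,\gamma}$ and $\kappa=\kappa_\alpha$. For (1), choose $X'\in M_{\alpha^*}$ with $X\subseteq i(X')$. Let $t$ run through terms of node $\alpha^*$ covering the functions from $N_\kappa$ to $X'$ in $M_{\alpha^*}$. Let $t'$ run through terms of node $\alpha$, in other variables, covering $N_{\lambda_\alpha}$. Take the terms $F(i(t)(t'))$, where $F\in M_\gamma$ retracts $i(X')$ onto $X$.

For (2), each term $i_{\beta,\gamma}(t)$ is the image under $i$ of a term of node $\alpha^*$. After forming tuples, the statement is therefore an assertion in $M_\gamma$ about $S$, a single $i(t)$ with $t$ of node $\alpha^*$, and a tuple $\vec z$ of terms with values in $N_{\lambda_\alpha}$. The entries of $\vec z$ are the small terms of lower node and the terms $t'$ from rule 4.

Write $S=i(f_S)(a_S)$ as in (c). For $x$ in a set in $M_{\alpha^*}$ containing the values of $t$, let $A(x)$ be the set of $(p,\vec y)\in N_\kappa$ such that the same assertion holds in $M_{\alpha^*}$ of $f_S(p)$, $x$ and $\vec y$. Then $A\in M_{\alpha^*}$, and the statement is equivalent to
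$$(a_S,\vec z)\in i(A(t)).$$
The term $A(t)$ has node $\alpha^*\le\alpha$, and it is small because $\kappa<\lambda_{\alpha^*}$. By (c), the displayed assertion is an $\alpha$-statement, so the induction hypothesis applies.

Suppose that $\gamma$ is a limit. For (1), use all $\beta\prec\gamma$ with $\beta\ge\eta$ and $X\in\operatorname{ran}i_{\beta,\gamma}$. Apply $i_{\beta,\gamma}$ to terms covering $i_{\beta,\gamma}^{-1}(X)$. There are only countably many such $\beta$.

For (2), the terms of node $\gamma$ have the form $i_{\beta_j,\gamma}(t_j)$. Choose $\beta\prec\gamma$ above $\eta$, the $\beta_j$, and the nodes of the remaining terms, such that $S=i_{\beta,\gamma}(S')$ for some $S'$. By (b), the map $i_{\beta,\gamma}$ fixes the values of the remaining terms. Replacing $S$ by $S'$ and $i_{\beta_j,\gamma}$ by $i_{\beta_j,\beta}$ gives an equivalent $\beta$-statement. ∎

We use this lemma through the following procedure, which we call *unfolding over $\eta$*. Consider a formula in which each bound variable $v$ has some node $\gamma(v)$, possibly above $\eta$, and a range $X_v\in M_{\gamma(v)}$. Choose terms $t_{v,l}$ of node $\gamma(v)$, for $l<\omega$, which cover $X_v$ and use fresh variables. Add a variable $e_v$ of node $\eta$ with range $\omega$.

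Replace quantification over $v$ by quantification over $e_v$ and the variables of all the $t_{v,l}$. Replace an atomic part $R$ with bound variables $v_1,\dots,v_k$ by
$$\bigvee_{l_1,\dots,l_k}\Bigl(\bigwedge_j e_{v_j}=l_j\ \wedge\ R(t_{v_1,l_1},\dots,t_{v_k,l_k})\Bigr).$$
The new formula is equivalent to the old one. If each resulting instance of each $R$ is equivalent to a $\gamma$-statement for some $\gamma\ge\eta$, then Lemma 3.6(2) turns it into an $\eta$-formula.

### Proof of Theorem 3.2

We use induction on $\eta$, for all countable spaced trees at once. Let $Z\subseteq X\in M_\eta$ be definable over $M_\eta$. We may assume that its definition has one free variable.

If $\eta$ is finite, then the proof of Proposition 1.3(2) shows that $M_\eta$ is $\omega$-covering. Since it contains all reals, it is closed under countable sequences. It thus contains the formula and all assignments, and so $Z\in M_\eta$.

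Otherwise write $\eta=\zeta+k$, with $\zeta$ a limit and $k$ finite. For all sufficiently large $\xi\prec\zeta$, we will find a spaced tree $\mathcal T^\xi$ with last node $\xi+k$ and last model $Q^\xi$, and an elementary map $\pi^\xi:Q^\xi\to M_\eta$, such that:

- **(i)** each member of $M_\eta$ is in $\operatorname{ran}\pi^\xi$ for all sufficiently large $\xi$;
- **(ii)** if $X\in\operatorname{ran}\pi^\xi$, then $(\pi^\xi)^{-1}[Z]$ is definable over $Q^\xi$.

This is enough. Since $\xi+k<\eta$, the induction hypothesis gives sets $z^\xi_l\in Q^\xi$ determining $(\pi^\xi)^{-1}[Z]$. Any two points of $X$ lie in the range of a common $\pi^\xi$. So the countably many sets $\pi^\xi(z^\xi_l)$ determine $Z$.

**Limit stages.** If $k=0$, take $\mathcal T^\xi=\mathcal T\restriction(\xi+1)$ and $\pi^\xi=i_{\xi,\zeta}$. Clause (i) is clear. For (ii), substitute the $\xi$-term $i_{\xi,\zeta}(x)$ for the free variable in the definition of $Z$, and unfold over $\xi$. The atoms become $\zeta$-statements, so we obtain a $\xi$-formula. Now apply Lemma 3.4.

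**Successor stages.** If $k>0$, we pull the last $k$ extenders back to $M_\xi$. The maps below form an embedding of trees in the sense of [Mi].

Take $\xi$ above those nodes $(\zeta+j)^*$, for $j<k$, which are less than $\zeta$. Take it also large enough that $\delta_\zeta=i_{\xi,\zeta}(\nu)$ for some $\nu$. Put $Q_0=M_\xi$ and $\pi_0=i_{\xi,\zeta}$.

Suppose that the maps $\pi_l:Q_l\to M_{\zeta+l}$ are defined for $l\le j$ and satisfy (i). For large $\xi$ we have $E_{\zeta+j}=\pi_j(F_j)$ for some $F_j$, and $\kappa_{\zeta+j}\in\operatorname{ran}\pi_l$ for all $l\le j$. Let $\lambda'_j$ be the length of $F_j$, and set
$$(P,\rho)=\begin{cases}(M_\beta,\mathrm{id})&\text{if }(\zeta+j)^*=\beta<\zeta,\\ (Q_l,\pi_l)&\text{if }(\zeta+j)^*=\zeta+l.\end{cases}$$
Let $Q_{j+1}=\operatorname{Ult}(P,F_j)$, and define
$$\pi_{j+1}\bigl(i_{F_j}(f)(a)\bigr)=i_{E_{\zeta+j}}(\rho(f))(\pi_j(a)).$$

We check that this follows the rules for a tree. Since $\mathcal T$ is spaced, $\delta_\xi\le\nu<\lambda'_0$. Inductively, $\pi_l$ and $\pi_j$ agree on the sets of rank less than $\lambda'_l$ when $l<j$. Hence the lengths are nondecreasing, and every $\pi_j$ is the identity on $N_{\delta_\xi}$. For $\beta<\xi$ it follows that $\operatorname{crit}(F_j)<\lambda_\beta$ if and only if $\kappa_{\zeta+j}<\lambda_\beta$. As in Proposition 1.4, $\operatorname{crit}(F_j)<\lambda'_l$ if and only if $\kappa_{\zeta+j}<\lambda_{\zeta+l}$.

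So $P$ is the model required by normality, and the shift lemma applies to $\pi_{j+1}$. Its defining formula shows that (i) persists. Let $\mathcal T^\xi$ be $\mathcal T\restriction(\xi+1)$ followed by $F_0,\dots,F_{k-1}$. This tree is spaced. Put $Q=Q^\xi=Q_k$ and $\pi=\pi^\xi=\pi_k$.

In the rest of this proof, $V_\nu$ and $V_{\nu+1}$ are computed in $M_\xi$, or equivalently in any $Q_j$.

**Claim.** *Every member of $M_{\zeta+j}$ has the form $\pi_j(f)(a)$, where $f\in Q_j$ has domain $V_\nu$ and $a\in N_{\delta_\zeta}$.*

For $j=0$ this is (b), since $\pi_0(V_\nu)=N_{\delta_\zeta}$. For the induction step let $E=E_{\zeta+j}$, and consider a member $i_E(g)(d)$ of $M_{\zeta+j+1}$. The elements of the required form are closed under application, so we may treat $d$ and $i_E(g)$ separately.

Write $d=\pi_j(f)(a)$, where the values of $f$ have rank less than $\lambda'_j$. By inaccessibility, $f$ itself has rank less than $\lambda'_j$. Thus $f\in Q_{j+1}$ and $d=\pi_{j+1}(f)(a)$.

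If $P=M_\beta$, then $i_E(g)=\pi_{j+1}(i_{F_j}(g))$. If $P=Q_l$, write $g=\pi_l(f')(a')$. In this case $\operatorname{crit}(E)\ge\delta_\zeta$, so $i_E$ fixes $a'$, and $i_E(g)=\pi_{j+1}(i_{F_j}(f'))(a')$. This proves the claim.

To prove (ii), substitute $\pi(x)$ for the free variable in the definition of $Z$. Choose $X'\in Q$ such that $\pi(X')$ includes the ranges of all the variables. Replace each bound variable $v$ by $\pi(f_v)(a_v)$, where $f_v$ ranges over the functions from $V_\nu$ to $X'$ in $Q$, and $a_v$ ranges over $N_{\delta_\zeta}$. Inside its quantifier, add the condition $\pi(f_v)(a_v)\in X_v$. By the claim this gives an equivalent formula.

Write the parameter of an atom as $S=\pi(f_S)(a_S)$. Since $\pi$ and $i_{\xi,\zeta}$ agree on $V_{\nu+1}$, the atom is equivalent to
$$(a_S,\vec a)\in i_{\xi,\zeta}\bigl(A(x,\vec f)\bigr)$$
for a function $A\in Q$ with values in $V_{\nu+1}$.

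Give the variables $a_v$ node $\zeta$, and unfold them over $\xi$ in the tree $\mathcal T$. Let $B$ be a variable of node $\xi$ with range $V_{\nu+1}$. For terms $\vec t$ of node $\zeta$, the assertion $(a_S,\vec t)\in i_{\xi,\zeta}(B)$ is a $\zeta$-statement. By Lemma 3.6 it is equivalent to a $\xi$-atom $(\vec m,\vec y,B)\in S'$, where $\vec m$ are messages from nodes below $\xi$ and $\vec y$ are the other variables of node $\xi$. In $M_\xi$, put
$$h(\vec y)=\{(\vec z,B):\vec z\text{ is from }N_{\delta_\xi},\ B\in V_{\nu+1},\ (\vec z,\vec y,B)\in S'\}.$$
The values of $h$ have rank less than $\nu+\omega<\lambda'_0$. So $h(\vec y)$ is a message from $\xi$ in the tree $\mathcal T^\xi$. Our atom has become
$$\bigl(\vec m,A(x,\vec f)\bigr)\in h(\vec y),$$
which is a $(\xi+k)$-atom of $\mathcal T^\xi$. Give the selector variables $e_v$ node $\xi+k$. We have now defined $\pi^{-1}[Z]$ by a $(\xi+k)$-formula of $\mathcal T^\xi$, and Lemma 3.4 gives (ii). ∎

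## 4. Uniqueness of Branches

Let $\mathcal T$ be a countable spaced tree of limit length. Suppose toward a contradiction that $b\ne c$ are cofinal well founded branches. Put
$$\delta=\sup_\alpha\lambda_\alpha,\qquad N=\bigcup_\alpha N_{\lambda_\alpha}.$$
Then $N$ is the $V_\delta$ of both $M_b$ and $M_c$, and it has size $\delta$ in each. Fix an increasing sequence $\langle\gamma_l:l<\omega\rangle$ of positive ordinals cofinal in $\delta$.

### Comparing well orderings

Call $Z\subseteq\delta\times\delta$ *amenable* if each $Z\cap(\gamma_l\times\gamma_l)$ belongs to $N$, and *definable* if each of these sets is definable over $N$. Formulas over $N$ may use quantifiers over $\delta$, read as countable disjunctions of quantifiers over the $\gamma_l$. They may also use amenable relations as predicates.

A *code* is a family $\langle z_{l,k},B_l:l,k<\omega\rangle$ with $z_{l,k}\in\mathcal P(\gamma_l\times\gamma_l)\cap N$ and $B_l\subseteq\mathcal P(\omega)$. It codes the set
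$$\bigcup_{l<\omega}\bigl\{p\in\gamma_l\times\gamma_l:\{k:p\in z_{l,k}\}\in B_l\bigr\}.$$
Every set of reals belongs to $N$. Membership of $p$ in the $l$th piece is expressed by
$$\exists y\in\mathcal P(\omega)\ \Bigl(y\in B_l\ \wedge\ \bigwedge_k(k\in y\leftrightarrow p\in z_{l,k})\Bigr).$$
Thus every coded set is definable. Moreover, by treating the $z_{l,k}$ and $B_l$ as variables, a formula over $N$ can quantify over all coded sets.

**Lemma 4.1.** *Every definable subset of $\delta\times\delta$ is coded.*

*Proof.* Let $Z$ be definable, fix $l$, and choose $\eta$ with $\gamma_l<\lambda_\eta$. In the definition of $Z\cap(\gamma_l\times\gamma_l)$, give the free variables node $\eta$. Give each bound variable $v$ a node $\alpha\ge\eta$ with $X_v\in N_{\lambda_\alpha}$, and unfold over $\eta$.

All the terms substituted are small, so each atom becomes a $\gamma$-statement for any sufficiently large $\gamma$. By Lemma 3.4 the set is definable over $M_\eta$. By Theorem 3.2 it is determined by countably many sets in $M_\eta$. Let the $z_{l,k}$ be their intersections with $\gamma_l\times\gamma_l$, and put
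$$B_l=\bigl\{\{k:p\in z_{l,k}\}:p\in Z\cap(\gamma_l\times\gamma_l)\bigr\}.\qquad∎$$

For a well ordering $u$ of $\delta$, write $|u|$ for its order type and $u|x$ for its initial segment below $x$. Let $\Phi(v,u)$ be the formula

> there are $x<\delta$ and a code for an isomorphism from $v$ onto $u|x$.

This is a single formula over $N$, in which $u$ and $v$ occur only as binary predicates. The next lemma is Cantor's comparability argument, with Lemma 4.1 serving as the comprehension axiom.

**Lemma 4.2.** *If $u$ and $v$ are amenable well orderings of $\delta$, then $|v|<|u|$ if and only if $\Phi(v,u)$.*

*Proof.* Clearly $\Phi(v,u)$ implies $|v|<|u|$. For the converse, let $C$ be the set of pairs $(y,x)$ such that there is a coded isomorphism from $v|y$ onto $u|x$. This set is definable, and so it is coded. It is contained in the usual comparison map between $v$ and $u$.

The restriction of a coded isomorphism to an initial segment $v|y'$ is definable, and hence coded. So $C$ is an isomorphism between initial segments of $v$ and $u$. If both segments were proper, say $v|y$ and $u|x$, then $C$ itself would witness that $(y,x)\in C$, which is absurd. Thus $C$ is the whole comparison map. If $|v|<|u|$, it witnesses $\Phi(v,u)$. ∎

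### Proof of Theorem 1.2

By symmetry, assume that
$$\theta=(\delta^+)^{M_b}\le(\delta^+)^{M_c}.$$
Proposition 1.3(1), applied to $\mathcal T^\frown b$, gives $\operatorname{cf}(\theta)>\omega$. Since $c$ is countable, $\operatorname{ran}(i_{m,c})\cap\theta$ is cofinal in $\theta$ for all sufficiently large $m\in c$.

Take a node of $c$ above $b\cap c$. Let $n$ be the least node of $b$ above it. Then $n$ is a successor ordinal and $n\notin c$. Branches are closed, so $m=\max(c\cap n)$ exists. By starting high enough we obtain $m\in c$ and $n\in b$ such that:

1. $m<n$, and $c$ has no node in the interval $(m,n]$;
2. $\operatorname{ran}(i_{m,c})\cap\theta$ is cofinal in $\theta$;
3. $\delta=i_{n,b}(\mu)=i_{m,c}(\mu')$ for some $\mu$ and $\mu'$.

By (b) we have $\mu\ge\lambda_{n-1}$. Put $\tau=(\mu^+)^{M_n}$. Every ordinal below $\theta$ is $i_{n,b}(f)(a)$ for some $a\in N$ and some $f:V_\mu\to\tau$ in $M_n$. Since $|V_\mu|=\mu$ in $M_n$, each such $f$ is bounded. Thus $i_{n,b}[\tau]$ is cofinal in $\theta$.

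Let $w$ be a variable of node $n$ ranging over the well orderings of $\mu$ in $M_n$. Let $w'$ be a variable of node $m$ ranging over the well orderings of $\mu'$ in $M_m$. Because both branches are well founded, $i_{n,b}(w)$ and $i_{m,c}(w')$ are amenable well orderings of $\delta$. By Lemma 4.2,
$$|i_{m,c}(w')|<|i_{n,b}(w)|\iff\Phi\bigl(i_{m,c}(w'),\,i_{n,b}(w)\bigr).$$

We claim that the right side is equivalent to an $n$-formula $\varphi(w',w)$. Unfold it over $n$ as in Lemma 4.1. The atoms over $N$ are handled as before. The other atoms are
$$(t,t')\in i_{n,b}(w)\qquad\text{and}\qquad(t,t')\in i_{m,c}(w'),$$
where $t$ and $t'$ are small terms.

For the second kind, take $\gamma\in c$ above $n$ and the nodes of $t$ and $t'$. The map $i_{\gamma,c}$ fixes the values of these terms, so the atom is equivalent to $(t,t')\in i_{m,\gamma}(w')$. By condition 1, $i_{m,\gamma}(w')$ is an $n$-term, and hence this is a $\gamma$-statement. This is where we use $b\ne c$. The first kind is treated in the same way, with $\gamma\in b$. This proves the claim.

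All messages of $\varphi$ come from nodes below $n$. By Proposition 1.3(2), some $\nu<\lambda_{n-1}$ is therefore adequate for $\varphi$ at $n$. Let $r$ be the rank of $\varphi$, and let the *type* of $w$ be $\operatorname{tp}_r$ of the constant function with value $w$. The map sending $w$ to its type belongs to $M_n$. By Lemma 3.3 with $I=\{n\}$, if $w_0$ and $w_1$ have the same type then
$$\varphi(w',w_0)\iff\varphi(w',w_1)\qquad\text{for every }w'.$$

In $M_n$, the number of types is at most $|V_{\nu+\omega_1}|<\lambda_{n-1}\le\mu$. Choose there one well ordering of each type which occurs. Their order types are bounded by some $\beta<\tau$, and we may take $\beta>\mu$.

By condition 2, there is an ordinal in $\operatorname{ran}(i_{m,c})$ strictly between $i_{n,b}(\beta)$ and $\theta$. It lies between $\delta$ and $(\delta^+)^{M_c}$, so it equals $|i_{m,c}(w')|$ for some $w'$. Since $i_{n,b}[\tau]$ is cofinal in $\theta$, there is $w_0$ such that $\varphi(w',w_0)$ holds. Let $w_1$ be the chosen well ordering with the same type as $w_0$. Then $\varphi(w',w_1)$ holds, and so
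$$i_{n,b}(\beta)<|i_{m,c}(w')|<|i_{n,b}(w_1)|\le i_{n,b}(\beta).$$
This contradiction proves the theorem for countable spaced trees. The reduction at the end of Section 1 gives it for all nice trees. ∎

### Other trees

The proof does not cover transfinite trees in which $\lambda_\alpha=\delta_\alpha$ at a countable limit node. That requires an extender of measurable length, and it invalidates the inequality $\nu<\lambda'_0$ in the proof of Theorem 3.2. We also make no claim about long extenders, overlapping trees, or $K^c$ constructions with partial background certificates.
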